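\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\rr}{\mathsf{r}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Alt}{Alt}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Fusion rules, tangles, and quantum groups at roots of unity}
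\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simple Lie algebra $\frg$ has a Verlinde fusion ring at each level. We prove that, at all but finitely many levels, every fusion category with these fusion rules is a quantum group fusion category twisted by a $3$-cocycle, and we prove the same for the untruncated fusion rules of $\frg$. No braiding, pivotal structure or unitary structure is assumed. For $\frg=\frsl_n$ these are theorems of Kazhdan and Wenzl. The result at roots of unity comes from a local recognition theorem: finitely many fusion rules, together with a tangle calculus of bounded size, identify the quantum group inside an arbitrary semisimple tensor category.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{tensor category} will mean a semisimple rigid monoidal category over an algebraically closed field $\FF$ of characteristic $0$, with finite-dimensional morphism spaces and simple unit object $\one$. Its \emph{fusion rules} are the multiplicities in tensor products of simple objects. They determine each centralizer algebra $\End(V^{\ot n})$ as an abstract algebra, but not the tensor product of morphisms. Benkart and Elduque \cite{BE} described three tensor categories by $3$-tangles. One comes from the $7$-dimensional cross product and has the fusion rules of $\mathsf G_2$. The other two, from the $3$-dimensional cross product and the Kaplansky superalgebra, are different categories with the same fusion rules. Our aim is to find all the tensor categories with the fusion rules of a given simple Lie algebra.

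Let $\frg$ be a simple Lie algebra with weight lattice $P$, root lattice $Q$, dominant weights $P_+$ and fundamental weights $\varpi_i$. Put $\rho=\sum\varpi_i$, and normalize the inner product so that $(\alpha,\alpha)=2$ for short roots. For a large integer $\ell$, let $\theta_\ell$ be the highest root $\theta$ if $(\theta,\theta)/2$ divides $\ell$, and the highest short root otherwise. Set
\[
A_\ell=\{\lambda\in P_+ : (\lambda+\rho,\theta_\ell)<\ell\},\qquad A_\infty=P_+ .
\]
Write $\ell(q)=\infty$ if $q\in\FF^\times$ is $1$ or is not a root of unity, and let $\ell(q)$ be the order of $q^2$ otherwise. For $\ell=\ell(q)$ large or infinite, the quantum group gives a tensor category $\cC(\frg,q)$ with simple objects $V_\lambda$, $\lambda\in A_\ell$, whose fusion rules depend only on $\ell$. A tensor category with these fusion rules is said to be \emph{of type $(\frg,\ell)$}. Type $(\frg,\infty)$ means the fusion rules of finite-dimensional $\frg$-modules, and $\ell=(k+h^\vee)(\theta,\theta)/2$ gives the Verlinde rules at level $k$. Any such category $\cC$ is graded by $P/Q$, so multiplying its associator by a $3$-cocycle $\omega$ on $P/Q$ produces another one, $\cC^\omega$.

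\begin{theorem}\label{th:main}
For every simple Lie algebra $\frg$ there is an integer $\ell_0$ such that the following hold for any tensor category $\cC$ of type $(\frg,\ell)$.
\begin{itemize}
\item[{\rm (a)}] If $\ell_0\le\ell<\infty$, then $\cC$ is monoidally equivalent to $\cC(\frg,q)^\omega$, where $q^2$ is a primitive $\ell$-th root of unity and $\omega\in H^3(P/Q,\FF^\times)$.
\item[{\rm (b)}] If $\ell=\infty$, then $\cC$ is monoidally equivalent to $\cC(\frg,q)^\omega$, where $q$ is $1$ or is not a root of unity and $\omega\in H^3(P/Q,\FF^\times)$.
\item[{\rm (c)}] In both cases the equivalence preserves the labels of the simple objects, and $\cC$ admits a pivotal structure. For $\frg$ of type $\mathsf G_2$, $\mathsf F_4$ or $\mathsf E_8$, it admits a braiding.
\end{itemize}
\end{theorem}

Part (a) rests on the fact that finitely many fusion rules are enough to recognize a quantum group. Define the \emph{size} of a weight by $\|\lambda\|=\langle\lambda,2\rho^\vee\rangle$.

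\begin{theorem}\label{th:local}
For every $\frg$ there is an integer $n_0$ with the following property. Suppose a tensor category $\cC$ contains pairwise nonisomorphic simple objects $V_\lambda$, for $\lambda\in P_+$ with $\|\lambda\|\le n_0$, such that $V_0=\one$ and $V_\kappa\ot V_\lambda$ decomposes as it does for $\frg$ whenever $\|\kappa+\lambda\|\le n_0$. Then a monoidal subcategory of $\cC$ containing the $V_{\varpi_i}$ has a full monoidal functor to some $\cC(\frg,q)^\omega$ that takes $V_{\varpi_i}$ to $V_{\varpi_i}$.
\end{theorem}

The integers $\ell_0$ and $n_0$ come from a compactness argument. We do not estimate them, and we do not treat the levels below $\ell_0$.

Section \ref{se:pr} collects facts on Cartan components, and Section \ref{se:6j} solves the pentagon equation for the $2\times2$ associator matrices attached to a simple root. Section \ref{se:rigid} shows that rigidity excludes the degenerate solutions. Part (b) of Theorem \ref{th:main} is proved in Section \ref{se:generic}. The final section proves Theorem \ref{th:local} and deduces part (a).

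Kazhdan and Wenzl \cite{KW} settled the case $\frg=\frsl_n$, including small levels; the braidings in that case are classified in \cite{CGY}. Outside type $\mathsf A$, the known results assume more structure. Ribbon categories were classified by Tuba and Wenzl \cite{TW} for $\mathsf O(n)$ and $\mathsf{Sp}(2n)$, by Copeland \cite{Co} for $\mathsf{SO}(n)$, and by Martirosyan and Wenzl \cite{MW} for $\mathsf G_2$. Pivotal categories generated by a trivalent vertex, among them the $\mathsf G_2$ spider of \cite{Ku}, are recognized in \cite{MPS}, and the unitary form of the problem is discussed in \cite{NY2}. These classifications start from the first few tensor powers of one small representation. We work instead with large highest weights, where all Lie types behave alike. The functor we build is modeled on the expectation values of intertwiners in \cite{EV} and on the limits over Cartan components in Kazhdan and Lusztig's proof of Drinfeld's equivalence (see \cite{NT}). The operators acting on it are those of Hayashi's face algebra \cite{Ha}. Section \ref{se:rigid} imitates the Gindikin--Karpelevich factorization, and Lemma \ref{le:ladder} adapts the light ladders of Elias \cite{El}.

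\section{Preliminaries}\label{se:pr}

\subsection{Quantum group categories}
Let $\alpha_i$ be the simple roots and $s_i$ the simple reflections. Write $\lambda(i)=\langle\lambda,\alpha_i^\vee\rangle$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$. If $\ell(q)=\infty$, then $\cC(\frg,q)$ consists of the finite-dimensional $P$-graded modules for $U_q(\frg)$, or for $U(\frg)$ when $q=1$. Our conventions are that $[e_i,f_j]=\delta_{ij}[\mu(i)]_{q_i}$ in weight $\mu$, and
\begin{equation}\label{eq:coprod}
\Delta(e_i)=e_i\ot K_i'+1\ot e_i,\qquad \Delta(f_i)=f_i\ot1+K_i\ot f_i,
\end{equation}
where $K_i$ and $K_i'$ act in weight $\mu$ by $q^{(\alpha_i,\mu)}$ and $q^{-(\alpha_i,\mu)}$.

If $\ell=\ell(q)$ is finite and large, we use the following facts from \cite{AP,Sa}. The tilting modules for Lusztig's quantum group form a rigid braided category, and $\cC(\frg,q)$ is its quotient by the negligible morphisms. For $\lambda\in A_\ell$, the Weyl module $V_\lambda$ is simple and tilting. For $X$ tilting, the space of module maps $V_\lambda\to X$ has dimension equal to the multiplicity of the Weyl character $\chi_\lambda$ in the character of $X$. There is a ring homomorphism from the representation ring of $\frg$ to that of $\cC(\frg,q)$ which sends $\chi_\lambda$ to $[V_\lambda]$ for $\lambda\in A_\ell$, and to $0$ for $\lambda$ on the \emph{outer wall} $(\lambda+\rho,\theta_\ell)=\ell$. The fusion multiplicities are at most the classical ones.

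\subsection{Cartan components}
From here until the end of Section \ref{se:generic}, $\cC$ is a strict tensor category of type $(\frg,\infty)$. The weights of an object $X$, its weight spaces $X_\mu$ and its dimension $\dim X$ refer to the $\frg$-module with the same decomposition. The weights in $S=\rho+P_+$ are called \emph{regular}. A statement holds for \emph{deep} $\lambda$ if it holds on some translate of $P_+$. Put
\[
E_X(\lambda,\tau)=\Hom(V_\tau,X\ot V_\lambda).
\]
The classical multiplicity formula of \cite{PRV} reads
\begin{equation}\label{eq:PRV}
\dim E_X(\lambda,\tau)=\dim\{x\in X_{\tau-\lambda} : e_i^{\lambda(i)+1}x=0\text{ for all }i\}.
\end{equation}
The \emph{depth} of a constituent $V_{\lambda+\nu-\gamma}$ of $V_\lambda\ot V_\nu$ is $\gamma$. The \emph{Cartan component} is the one of depth $0$. Choose $s_{\lambda,\nu}:V_{\lambda+\nu}\to V_\lambda\ot V_\nu$ and $p_{\lambda,\nu}:V_\lambda\ot V_\nu\to V_{\lambda+\nu}$ with $ps=1$, both being identities when $\lambda$ or $\nu$ is $0$. On $V_\kappa\ot V_\lambda\ot V_\nu$ we have
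\begin{equation}\label{eq:c}
(s\ot1)s=c(\kappa,\lambda,\nu)(1\ot s)s,\qquad p(p\ot1)=c(\kappa,\lambda,\nu)^{-1}p(1\ot p)
\end{equation}
for a $3$-cocycle $c$ on the free commutative monoid $P_+$. Recall that $H^n(P_+,\FF^\times)=H^n(P,\FF^\times)$, and that antisymmetrization identifies this group with $\Hom(\bigwedge^nP,\FF^\times)$.

For $a:V_{\tau'}\to V_\tau\ot W$ and $b:V_\lambda\ot W\to V_{\lambda'}$, define
\[
\Lambda(a,b):E_X(\lambda,\tau)\to E_X(\lambda',\tau'),\qquad \varphi\mapsto(1\ot b)(\varphi\ot1)a .
\]
For any morphism $g:W\to W'$, and whenever the expressions make sense,
\begin{equation}\label{eq:rules}
\begin{split}
\Lambda(a',b')\Lambda(a,b)&=\Lambda\bigl((a\ot1)a',\,b'(b\ot1)\bigr),\\
\Lambda\bigl((1\ot g)a,b\bigr)&=\Lambda\bigl(a,b(1\ot g)\bigr).
\end{split}
\end{equation}
In particular, the maps $T_\nu=\Lambda(s_{\tau,\nu},p_{\lambda,\nu})$ satisfy
\begin{equation}\label{eq:TT}
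T_{\nu'}T_\nu=c(\tau,\nu,\nu')\,c(\lambda,\nu,\nu')^{-1}\,T_{\nu+\nu'} .
\end{equation}
The product $\varphi*\varphi'=(1\ot\varphi')\varphi$ identifies $\bigoplus_\sigma E_X(\sigma,\tau)\ot E_Y(\lambda,\sigma)$ with $E_{X\ot Y}(\lambda,\tau)$. Decomposing $V_\sigma\ot V_\nu$ into simple objects, we see that for $a:V_{\tau'}\to V_\tau\ot V_\nu$,
\begin{equation}\label{eq:tri}
\Lambda(a,p)(\varphi*\varphi')=\Lambda(a,p)\varphi*T_\nu\varphi'+(\text{terms with middle weight}<\sigma+\nu).
\end{equation}
So $T_\nu$ preserves the filtration of $E_{X\ot Y}$ by $\sigma-\lambda$, and it acts as $T_\nu\ot T_\nu$ on the associated graded space.

\begin{lemma}\label{le:deep}
Fix $X$ and $\mu$. For deep $\lambda$, every $T_\nu$ is bijective on $E_X(\lambda,\lambda+\mu)$.
\end{lemma}

\begin{proof}
The least rank of the maps $T_\nu$ on $E_X(\lambda,\lambda+\mu)$ is at most $\dim X_\mu$, and by \eqref{eq:TT} it does not decrease when a dominant weight is added to $\lambda$. Its eventual value $r_\mu(X)$ is the dimension of the direct limit along any sequence $\lambda+m\rho$. Let $r(X)=\sum_\mu r_\mu(X)$. Then $r$ is additive, it is multiplicative by \eqref{eq:tri}, and $r(V_\kappa)\ge1$ because $T_\nu s_{\kappa,\lambda}\ne0$. Hence $r(X)^m$ is at least the length of $X^{\ot m}$. By Weyl's dimension formula, that length is at least $(\dim X)^m$ divided by a polynomial in $m$. Thus $r(X)\ge\dim X$, and $r_\mu(X)=\dim X_\mu$ for all $\mu$.
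\end{proof}

Applied to the opposite category, the lemma gives the same conclusion for the maps $T_\nu^\vee\varphi'=p(\varphi'\ot1)(1\ot s)$ on $\Hom(X\ot V_\lambda,V_{\lambda+\mu})$.

\section{$6j$-symbols of depth one}\label{se:6j}

Fix a simple root $\alpha=\alpha_i$, and put
\[
H(\lambda_1,\dots,\lambda_n)=\Hom(V_{\lambda_1+\dots+\lambda_n-\alpha},V_{\lambda_1}\ot\cdots\ot V_{\lambda_n}).
\]
If exactly $m\ge1$ of the numbers $\lambda_k(i)$ are positive, this space has dimension $m-1$. In this section all the $\lambda_k$ are regular. Projecting the first two factors onto their constituent of depth $\alpha$ gives an idempotent $\Pi_{12}$ of rank one. The idempotent $\Pi_{12,3}$ projects the first two factors onto their Cartan component, and then projects $V_{\lambda_1+\lambda_2}\ot V_{\lambda_3}$ onto its constituent of depth $\alpha$. Other subscripts are read in the same way. On $H(\kappa,\lambda,\nu)$ we have $\Pi_{12}+\Pi_{12,3}=1=\Pi_{23}+\Pi_{1,23}$, and we set
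\[
x(\kappa,\lambda,\nu)=\tr(\Pi_{12}\Pi_{23})=\tr(\Pi_{12,3}\Pi_{1,23}).
\]

\subsection{Degenerate and nondegenerate roots}
On the $3$-dimensional space $H(\lambda_1,\dots,\lambda_4)$, let $E_1,\dots,E_5$ denote
\[
\Pi_{12},\quad\Pi_{23},\quad\Pi_{34},\quad\Pi_{123,4},\quad\Pi_{1,234}.
\]
With indices modulo $5$, $E_kE_{k\pm2}=0$. Thus $G=1-E_1-E_4=\Pi_{12,3}$ is an idempotent of rank one, and
\begin{equation}\label{eq:G}
E_2E_3=E_2GE_3,\qquad E_3E_2=E_3GE_2 .
\end{equation}
It follows that $\tr(E_2E_3)=\tr(E_2G)\tr(E_3G)$. By cyclic symmetry, the numbers $y_k=\tr(E_kE_{k+1})$ satisfy $y_k=(1-y_{k-1})(1-y_{k+1})$. Writing $x_{12,3,4}$ for $x(\lambda_1+\lambda_2,\lambda_3,\lambda_4)$, and so on, these equations are
\begin{subequations}\label{eq:five}
\begin{align}
x_{2,3,4}&=(1-x_{1,2,3})\,x_{12,3,4},\label{eq:5a}\\
x_{1,2,3}&=(1-x_{2,3,4})\,x_{1,2,34},\label{eq:5b}\\
x_{1,23,4}&=x_{12,3,4}\,x_{1,2,34},\label{eq:5c}\\
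1-x_{12,3,4}&=(1-x_{2,3,4})(1-x_{1,23,4}),\label{eq:5d}\\
1-x_{1,2,34}&=(1-x_{1,2,3})(1-x_{1,23,4}).\label{eq:5e}
\end{align}
\end{subequations}

\begin{lemma}\label{le:dich}
Either $x$ never takes the values $0$ and $1$, or $x$ is identically $0$. In the second case, one of the products $\Pi_{12}\Pi_{23}$, $\Pi_{23}\Pi_{12}$ vanishes on $H(\lambda,\rho,\rho)$ for all $\lambda\in S$ simultaneously.
\end{lemma}

\begin{proof}
For $\kappa,\lambda\in S$ we have $m\lambda\in\kappa+S$ for large $m$. Suppose $x(\kappa,\lambda,\nu)=1$. Then $x(m\lambda,\lambda,m\lambda)=1$ for large $m$, by \eqref{eq:5d} and \eqref{eq:5e}. If $x(\lambda,\lambda,\lambda)=0$, then \eqref{eq:5a} and \eqref{eq:5b} give inductively $x(m\lambda,\lambda,\lambda)=x(\lambda,\lambda,m\lambda)=0$, and then $x(m\lambda,\lambda,m\lambda)=0$. If $x(\lambda,\lambda,\lambda)\ne0$, then \eqref{eq:5a}--\eqref{eq:5c} show that $x\ne0$ on all triples of multiples of $\lambda$, and so $x\ne1$ on them by \eqref{eq:5a}. Both cases are contradictory, so $x$ is never $1$.

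Now \eqref{eq:5a} and \eqref{eq:5b} show that the vanishing of $x(\kappa,\lambda,\nu)$ depends only on $\lambda$. By \eqref{eq:5c}, it vanishes for $\lambda+\lambda'$ if and only if it does for $\lambda$ or for $\lambda'$. So if it vanishes for one $\lambda$, it vanishes for a large multiple of any $\lambda'$, and hence for $\lambda'$.

Finally, let $x=0$. For each triple one of the two products is zero, since the idempotents have rank one. In \eqref{eq:G} we have $\tr(E_2G)=1$, so $E_2E_3=0$ if and only if $GE_3=0$, and likewise in the other order. Thus the vanishing of either product does not depend on the first weight.
\end{proof}

We call $\alpha$ \emph{degenerate} if $x=0$, and \emph{nondegenerate} otherwise.

\subsection{A normal form}
Given elements $a(\lambda,\nu)\in H(\lambda,\nu)$, define elements of $H(\kappa,\lambda,\nu)$ by
\[
a_{12}=(a\ot1)s,\quad a_{12,3}=(s\ot1)a,\quad a_{23}=(1\ot a)s,\quad a_{1,23}=(1\ot s)a .
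\]
Given $b(\lambda,\nu):V_\lambda\ot V_\nu\to V_{\lambda+\nu-\alpha}$, put $b_{12}=p(b\ot1)$ and $b_{12,3}=b(p\ot1)$.

\begin{proposition}\label{pr:normal}
Assume that all the simple roots are nondegenerate. Then the maps $s$ can be chosen so that $c=1$. Moreover, for each simple root $\alpha$ there are characters $K,K'$ of $P$, a function $h:P\to\FF$ with no zeros on $S$, and nonzero morphisms $a$, $b$ as above, such that
\begin{subequations}\label{eq:normal}
\begin{gather}
h(\kappa+\lambda)=h(\kappa)K'(\lambda)+K(\kappa)h(\lambda),\label{eq:h}\\
(1\ot p)a_{12}=(1\ot p)a_{12,3}=a,\qquad b_{12}(1\ot s)=b_{12,3}(1\ot s)=b,\label{eq:ab}\\
a_{12,3}-a_{12}=\frac{h(\kappa+\lambda)}{h(\lambda)}\,a_{23},\qquad a_{1,23}=(1-x)a_{12}+x\,a_{12,3},\label{eq:a23}\\
N(\kappa,\lambda)=\frac{K(\kappa)K'(\kappa)h(\lambda)}{h(\kappa)h(\kappa+\lambda)},\qquad
x=\frac{N(\kappa+\lambda,\nu)}{N(\kappa,\lambda+\nu)}=1-\frac{N(\kappa,\lambda)}{N(\kappa,\lambda+\nu)},\label{eq:N}
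\end{gather}
\end{subequations}
where $x=x(\kappa,\lambda,\nu)$ and $N(\kappa,\lambda)^{-1}$ is the scalar $b(\kappa,\lambda)a(\kappa,\lambda)$. The statement remains true if $K$ and $K'$ are interchanged.
\end{proposition}

\begin{proof}
Suppose first that $c=1$. Since $x\ne0,1$, the maps
\[
H(\kappa,\lambda)\to H(\kappa,\lambda+\nu)\leftarrow H(\kappa+\lambda,\nu)
\]
given by $a\mapsto(1\ot p)a_{12}$ and $a\mapsto(1\ot p)a_{12,3}$ are isomorphisms of lines. By \eqref{eq:c}, each family is transitive and the two families commute. Take the direct limit over the second argument, and then the inverse limit over the first. The result is a line, and a nonzero element of it gives morphisms $a$ satisfying \eqref{eq:ab}. The morphisms $b$ are obtained dually.

Apply $1=N(\kappa,\lambda)a_{12}b_{12}+N(\kappa+\lambda,\nu)a_{12,3}b_{12,3}$ to $a_{1,23}$. This gives
\[
N(\kappa,\lambda+\nu)\,a_{1,23}=N(\kappa,\lambda)\,a_{12}+N(\kappa+\lambda,\nu)\,a_{12,3}.
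\]
Composing with $1\ot p$ yields $N(\kappa,\lambda+\nu)=N(\kappa,\lambda)+N(\kappa+\lambda,\nu)$, so $N(\kappa,\lambda)=u(\kappa)-u(\kappa+\lambda)$ for a function $u$ on $S$. As $\Pi_{1,23}a_{12,3}=a_{1,23}$, we also get the formulas for $x$ and $a_{1,23}$.

Set $u(0)=\infty$. Equation \eqref{eq:5a} now says that the cross-ratio of the values of $u$ at $0,\ \lambda_2,\ \lambda_2+\lambda_3,\ \lambda_2+\lambda_3+\lambda_4$ does not change when $\lambda_1$ is added to all four points. Holding the last two points fixed and deep, and varying $\lambda_2$, we find for each $\kappa\in S$ a M\"obius transformation $M_\kappa$ with $u(\kappa+\lambda)=M_\kappa(u(\lambda))$ for all $\lambda\in S\cup\{0\}$. These extend to a homomorphism $P\to\mathrm{PGL}_2(\FF)$. The values $u(m\kappa)$ are distinct, so the image is an abelian group containing an element of infinite order, and therefore it has a fixed point. This point is not $\infty$, and adding a constant to $u$ makes it $0$. Then $w=1/u$ extends to $P$, and
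\[
w(\kappa+\lambda)=w(\kappa)+t(\kappa)w(\lambda),\qquad N(\kappa,\lambda)=\frac{t(\kappa)w(\lambda)}{w(\kappa)w(\kappa+\lambda)}
\]
for a character $t$ of $P$.

The vector $a_{23}$ spans the kernel of $1\ot p$, so $a_{23}=C(a_{12,3}-a_{12})$ with $C\ne0$. The map $T_{\nu'}$ from $H(\kappa,\lambda,\nu)$ to $H(\kappa,\lambda,\nu+\nu')$ preserves $a_{12}$, $a_{12,3}$ and $a_{23}$. Hence $C=C(\kappa,\lambda)$ does not depend on $\nu$. The map
\[
(1\ot1\ot p)(1\ot s\ot1):H(\kappa,\lambda+\lambda',\nu)\to H(\kappa,\lambda,\lambda'+\nu)
\]
preserves $a_{23}$ and $a_{12,3}$, and sends $a_{12}$ to $(1-x')a_{12}+x'a_{12,3}$, where $x'=x(\kappa,\lambda,\lambda')$. So $C(\kappa,\lambda)=(1-x')C(\kappa,\lambda+\lambda')$, and $C/N$ depends only on $\kappa$. We may therefore write
\[
C(\kappa,\lambda)=\frac{w(\lambda)}{K'(\kappa)\,w(\kappa+\lambda)}
\]
for a function $K':S\to\FF^\times$. Next apply $\xi\mapsto\Pi_{123,4}(1_{V_{\kappa'}}\ot\xi)s$ to the equation defining $C$. It kills $a_{12}$, and we obtain
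\begin{equation}\label{eq:CC}
C(\kappa'+\kappa,\lambda)=C(\kappa,\lambda)\,C(\kappa',\kappa+\lambda).
\end{equation}
Thus $K'$ is multiplicative. Putting $K=tK'$ and $h=wK'$ gives \eqref{eq:normal}. The symmetry in $K$ and $K'$ follows by exchanging $\kappa$ and $\lambda$ in \eqref{eq:h}.

It remains to prove that $c$ is a coboundary. We may assume that it is defined on $P$. Form the Deligne product of $\cC$ with the category of $P$-graded spaces, the latter having simple objects $k_\lambda$ and the associator that cancels $c$. The objects $\widehat V_\lambda=V_\lambda\boxtimes k_\lambda$ then have coassociative Cartan maps. Put $z=\one\boxtimes k_\alpha$, and choose isomorphisms $\beta_\kappa:k_\alpha\ot k_\kappa\to k_\kappa\ot k_\alpha$. Repeat the argument above with $\widehat V_\lambda$ in place of $V_\lambda$ and with $z\ot\widehat V_{\lambda+\nu-\alpha}$ as the source of $a(\lambda,\nu)$. Factors are split off this source on the right by $1\ot s$, and on the left by $(\beta_\kappa\ot1)(1\ot s)$.

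The two splittings commute, and two successive splittings on the left occur only in the derivation of \eqref{eq:CC}. That equation acquires a factor $\gamma(\kappa',\kappa)$, the $2$-cocycle measuring the failure of $\beta$ to be a half-braiding. It now says that $\gamma(\kappa',\kappa)^{\pm1}=K'(\kappa+\kappa')/K'(\kappa)K'(\kappa')$ on $S$, so $\gamma$ is symmetric. But up to inversion and a coboundary, $\gamma(\kappa',\kappa)$ equals $c(\alpha,\kappa',\kappa)c(\kappa',\kappa,\alpha)/c(\kappa',\alpha,\kappa)$, whose antisymmetrization is $\Alt c(\alpha,\kappa',\kappa)$. Since this applies to every simple root, $\Alt c$ factors through $\bigwedge^3(P/Q)$. That group is zero because $P/Q$ is generated by two elements.
\end{proof}

\section{Rigidity}\label{se:rigid}

Degenerate roots do occur in monoidal categories that are not rigid, such as the linearized category of crystals. Suppose in this section that $\alpha=\alpha_i$ is degenerate in $\cC$. Put $\eta=2\rho-\alpha$, so that $\eta(i)=0$ and $\eta(j)>0$ for $j\ne i$. We reach a contradiction in four steps. The first three show that a dimension function vanishes on the hyperplane $\lambda(i)=-1$, and the fourth shows that it cannot.

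\medskip\noindent\textbf{1.} \emph{Let $\lambda,\tau\in P$ satisfy $\lambda(i),\tau(i)\ge0$. Then $T_\eta$ is bijective on $E_X(\lambda+m\eta,\tau+m\eta)$ for all large $m$.}

\smallskip
Let $\mm_X(\lambda,\tau)$ be the eventual dimension of these spaces, and let $\rr_X(\lambda,\tau)$ be the dimension of their direct limit. We must show that the matrix $\delta_X=\mm_X-\rr_X$ is zero, and we may take $X$ simple. By \eqref{eq:tri}, $\mm_{X\ot Y}=\mm_Y\mm_X$ and $\rr_{X\ot Y}=\rr_Y\rr_X$. Since $X\ot Y\cong Y\ot X$, it follows that
\begin{equation}\label{eq:delta}
\delta_X\rr_Y+\mm_X\delta_Y=\mm_Y\delta_X+\delta_Y\rr_X .
\end{equation}
By Lemma \ref{le:deep}, $\delta_X(\lambda,\tau)=0$ once $\lambda(i)$ exceeds a bound depending on $X$.

Call a weight $\mu$ of $V_\kappa$ \emph{bad} if $\delta_{V_\kappa}(\lambda,\lambda+\mu)\ne0$ for some $\lambda$. For $y\in P\ot\mathbb R$, put
\[
D_\kappa(y)=\max_{\mu\text{ a weight of }V_\kappa}(y,\mu)-\max_{\mu\text{ bad}}(y,\mu)\ \in[0,\infty].
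\]
Let $(y,\cdot)$ be injective on $P$, and let $\mu'$ be the weight of $Y=V_{\kappa'}$ at which it is largest. We claim that
\begin{equation}\label{eq:push}
\mu'(i)>0\quad\Longrightarrow\quad D_{\kappa'}(y)\le D_\kappa(y)\ \text{ for all }\kappa .
\end{equation}
Suppose not. Let $\mu$ be the bad weight of $X=V_\kappa$ with $(y,\mu)$ largest, and take $\lambda$ with $\delta_X(\lambda,\lambda+\mu)\ne0$. The terms containing $\delta_Y$ contribute nothing to the entry $(\lambda,\lambda+\mu+\mu')$ of \eqref{eq:delta}. Also $\mu'$ is not bad, so $\rr_Y(\sigma,\sigma+\mu')=\mm_Y(\sigma,\sigma+\mu')=1$ for all $\sigma$, by \eqref{eq:PRV}. That entry therefore reads $\delta_X(\lambda,\lambda+\mu)=\delta_X(\lambda+\mu',\lambda+\mu'+\mu)$. Iterating gives nonzero entries with $\lambda(i)$ unbounded, which is impossible.

Assume that some bad weight exists. By \eqref{eq:push}, $V_\rho$ has one, so $D_\rho$ is finite and continuous. Take $y_0$ with $(y_0,\alpha)>0$, and write $y_0=\sum c_jw\varpi_j$ with $w$ in the Weyl group and $c_j\ge0$. Some $j$ has $c_j>0$ and $(w\varpi_j)(i)>0$. For $y$ near $y_0$, the first maximum in $D_{\varpi_j}(y)$ is attained at $w\varpi_j$, so $D_{\varpi_j}$ is concave there. It agrees there with $D_\rho$, by two applications of \eqref{eq:push} and continuity. Thus $D_\rho$ is locally concave on the half-space $(y,\alpha)>0$, and hence concave on its closure.

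In particular $D_\rho(\eta)+D_\rho(-\eta)\le2D_\rho(0)=0$. So $D_\rho(\eta)=0$, which means that $\rho$ or $\rho-\alpha$ is a bad weight of $V_\rho$. But $V_\lambda\ot V_\eta$ has no constituent of depth $\alpha$. For these two weights $1\ot sp$ therefore fixes $(\varphi\ot1)s$, and $T_\eta$ is injective. This contradiction completes the step.

\medskip\noindent\textbf{2.} \emph{If $\lambda(i)\ge1$ and $\tau(i)\ge0$, then for all large $m$, every $T_\nu$ is injective on $E_X(\lambda+m\eta,\tau+m\eta)$.}

\smallskip
Replace $\lambda$ and $\tau$ by their translates. Then $\lambda$ is regular, and either $\tau$ is regular or $\tau(i)=0$. Choose any nonzero $a$ and $b$, and form $a'=a_{12,3}$ for the triple $(\tau,\rho,\rho)$ and $b'=b_{12,3}$ for the triple $(\lambda,\rho,\rho)$. With $\Pi=\Pi_{23}$, the rules \eqref{eq:rules} give
\[
\Lambda(a,b)\,T_\rho=\Lambda(a',b')=\Lambda(\Pi a',b'\Pi)+\Lambda\bigl((1-\Pi)a',b'(1-\Pi)\bigr).
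\]
If $\tau(i)=0$, then $H(\tau,\rho,\rho)$ is a line and $\Pi a'=a'$. Otherwise Lemma \ref{le:dich} gives $(1-\Pi)a'=0$ or $b'(1-\Pi)=0$. So the last term vanishes. Because $x\ne1$, the other term is a nonzero multiple of $T_\eta$. Hence $\ker T_\rho\subseteq\ker T_\eta$, and by \eqref{eq:TT} and induction, $\ker T_{n\rho}\subseteq\ker T_{n\eta}$ for all $n$. The latter kernel is zero by Step \textbf{1}.

\medskip\noindent\textbf{3.} For $g:X^{**}\to X$, let $\Tr g=\mathrm{ev}_X(1\ot g)\,\mathrm{coev}_{X^*}$. Choose isomorphisms $\psi_\lambda:V_\lambda^{**}\to V_\lambda$, and put $d(\lambda)=\Tr\psi_\lambda$. The trace is additive and multiplicative, and $d(\lambda)\ne0$ \cite[\S\S4.7--4.8]{EGNO}. An \emph{exponential polynomial} is a function on $P$ whose translates span a finite-dimensional space. These functions form a ring, and one that vanishes for deep $\lambda$ is zero. We prove the following.

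\smallskip
\emph{There is an exponential polynomial $\tilde d$ that agrees with $d$ on deep weights. For each $\lambda\in P$ and all large $m$, the value $\tilde d(\lambda+m\eta)$ equals $d(\lambda+m\eta)$ if $\lambda(i)\ge0$, and equals $0$ if $\lambda(i)=-1$.}

\smallskip
Define an invertible operator $\Psi$ on $E_{V_\kappa}(\lambda,\tau)$ by $(\psi_\kappa\ot\psi_\lambda)\varphi^{**}=(\Psi\varphi)\psi_\tau$. Taking the trace of $\psi_\kappa\ot\psi_\lambda$ gives
\begin{equation}\label{eq:dd}
d(\kappa)d(\lambda)=\sum_\mu\tr\bigl(\Psi\mid E_{V_\kappa}(\lambda,\lambda+\mu)\bigr)\,d(\lambda+\mu).
\end{equation}
We have $\Psi s_{\lambda,\nu}=B(\lambda,\nu)s_{\lambda,\nu}$ for a $2$-cocycle $B$. After rescaling the $\psi_\lambda$, it is a bicharacter with $B(\varpi_j,\varpi_k)=1$ for $j\ge k$. From $(\psi\ot\psi)s^{**}=Bs\psi$ and $p(\psi\ot\psi)=B\psi p^{**}$ we get $\Psi T_\nu=B(\mu,\nu)T_\nu\Psi$ on $E_{V_\kappa}(\lambda,\lambda+\mu)$. So there are constants $c_{\kappa,\mu}$, nonzero for extremal weights $\mu$, such that the trace in \eqref{eq:dd} is $c_{\kappa,\mu}B(\mu,\lambda)$ whenever all the $T_\nu$ are bijective on that space. For deep $\lambda$, then,
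\begin{equation}\label{eq:rec}
d(\kappa)d(\lambda)=\sum_\mu c_{\kappa,\mu}\,(U_\mu d)(\lambda),\qquad (U_\mu d)(\lambda)=B(\mu,\lambda)\,d(\lambda+\mu).
\end{equation}

Work modulo functions that vanish on deep weights, and note that $U_\xi U_\mu=B(\mu,\xi)U_{\xi+\mu}$. Let $\nu\in P_+$ have $\nu(j)\ge2$, and let $w$ be in the Weyl group. Apply $U_\xi$, with $\xi=w(\nu-\varpi_j)$, to \eqref{eq:rec} for $\kappa=\varpi_j$. This expresses $U_{w\nu}d$ through $U_\xi d$ and the $U_{\xi+\mu}d$ with $\mu\ne w\varpi_j$. All these indices are shorter than $w\nu$, because $(\xi,\mu)<(\xi,w\varpi_j)$ and $(\mu,\mu)\le(\varpi_j,\varpi_j)$. Hence the $U_\mu d$ span a nonzero finite-dimensional space. Taking determinants of commutators on it shows that $B$ has finite order. So $U_\mu$ is an ordinary translation for $\mu$ in a sublattice of finite index, and the ordinary translates of $d$ also span a finite-dimensional space. Therefore $d$ agrees on deep weights with a matrix coefficient $\tilde d$ of this representation of $P$, and $\tilde d$ satisfies the recurrence \eqref{eq:rec} for all $\lambda\in P$.

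The remaining assertion holds when $\lambda(i)$ is large, and we use descending induction on $\lambda(i)\ge-1$. Let $\kappa$ be the dominant root conjugate to $\alpha$, and put $\lambda'=\lambda+\alpha+m\eta$, so that $\lambda'(i)\ge1$. The weights of $V_\kappa$ are no longer than $\alpha$, so $|\mu(i)|\le1$ for those $\mu\ne\pm\alpha$. By \eqref{eq:PRV}, $E_{V_\kappa}(\lambda',\lambda'+\mu)$ has the full dimension $\dim(V_\kappa)_\mu$, with one exception: if $\lambda(i)=-1$, the term $\mu=-\alpha$ is absent. By Step \textbf{2}, all the $T_\nu$ are bijective on the spaces that are present. So \eqref{eq:dd} at $\lambda'$ is \eqref{eq:rec}, with the term $\mu=-\alpha$ omitted if $\lambda(i)=-1$. Compare this with the recurrence for $\tilde d$. All the other terms agree by induction, and $c_{\kappa,-\alpha}\ne0$. This gives the stated value of $\tilde d(\lambda+m\eta)$.

\medskip\noindent\textbf{4.} Let $\mu\in P$ have dominant conjugate $\kappa$. For deep $\lambda$, the spaces $E_{V_\kappa}(\lambda,\lambda+\mu)$ and $\Hom(V_\kappa\ot V_\lambda,V_{\lambda+\mu})$ are lines. The scalars in \eqref{eq:TT} cancel in $T_\nu\ot T_\nu^\vee$, so there is a family of nonzero tensors $\varphi_\lambda\ot\varphi'_\lambda$ preserved by these maps. Put $g_\mu(\lambda)=\varphi'_\lambda\varphi_\lambda\in\FF^\times$. Write $\doteq$ for equality on deep weights up to a nonzero constant factor. Then
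\begin{subequations}
\begin{align}
g_{\mu+\mu'}(\lambda)&\doteq g_\mu(\lambda+\mu')\,g_{\mu'}(\lambda)\quad\text{for $\mu,\mu'$ in one closed chamber},\label{eq:g1}\\
g_{\rho-\alpha}(\lambda)&\doteq1,\label{eq:g2}\\
g_{-\rho}(\lambda+\rho)&\doteq B(\rho,\lambda)\,d(\lambda+\rho)/d(\lambda).\label{eq:g3}
\end{align}
\end{subequations}
For \eqref{eq:g1}, observe that $E_{V_\kappa\ot V_{\kappa'}}(\lambda,\lambda+\mu+\mu')$ is a line. It comes from the summand $V_{\kappa+\kappa'}$, and also from the middle weight $\lambda+\mu'$, so \eqref{eq:tri} applies. For \eqref{eq:g2}, the ratio of the values at $\lambda+\nu$ and $\lambda$ is $\tr(\Pi_{12}\Pi_{1,23})=1-x(\rho,\lambda,\nu)=1$ for all regular $\nu$. For \eqref{eq:g3}, use the maps
\[
(1\ot p(\psi_\rho\ot1))(\mathrm{coev}\ot1)\quad\text{and}\quad(\mathrm{ev}\ot1)(1\ot s)
\]
between $V_\lambda$ and $V_\rho^*\ot V_{\rho+\lambda}$. By \eqref{eq:c}, they form a compatible family. Their composite, multiplied by $d(\lambda)$, is $\Tr\bigl(sp(\psi_\rho\ot\psi_\lambda)\bigr)=B(\rho,\lambda)d(\lambda+\rho)$.

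Choose a minimal gallery $C_0,\dots,C_n$ from the dominant chamber to its negative, with $C_1=s_iC_0$. Put $\xi_0=\rho-\alpha$ and $\xi_n=-\rho$. For $0<k<n$, take $\xi_k\in P$ in the relative interior of the wall between $C_k$ and $C_{k+1}$. Then $\xi_{k-1},\xi_k\in C_k$, and $\xi_k(i)<0$ for all $k$. Let $(\partial_\xi g)(\lambda)=g(\lambda+\xi)/g(\lambda)$. By \eqref{eq:g1}, $\partial_{\xi_{k-1}}g_{\xi_k}\doteq\partial_{\xi_k}g_{\xi_{k-1}}$. Starting from \eqref{eq:g2}, induction gives $\partial_{\xi_0}\cdots\partial_{\xi_{k-1}}g_{\xi_k}\doteq1$. For $k=n$, \eqref{eq:g3} turns this into $\partial_{\xi_0}\cdots\partial_{\xi_n}d\doteq1$. Writing $\xi_I=\sum_{k\in I}\xi_k$ for $I\subseteq\{0,\dots,n\}$, we obtain a constant $c_0\ne0$ with
\[
\prod_{|I|\text{ even}}\tilde d(\lambda+\xi_I)=c_0\prod_{|I|\text{ odd}}\tilde d(\lambda+\xi_I)
\]
for deep $\lambda$, and therefore for all $\lambda\in P$. Take $\lambda$ with $(\lambda+\xi_0+\dots+\xi_n)(i)=-1$, and add a large multiple of $\eta$ to it. By Step \textbf{3}, exactly one factor in this equation is zero, which is absurd. We have proved the following.

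\begin{theorem}\label{th:nondeg}
In a tensor category of type $(\frg,\infty)$, every simple root is nondegenerate.
\end{theorem}

\section{Untruncated fusion rules}\label{se:generic}

By Theorem \ref{th:nondeg} and Proposition \ref{pr:normal}, we may now assume that $c=1$ and fix $a^i,b^i,h_i,K_i,K_i'$ for each $i$. Define
\[
F(X)=\bigoplus_{\mu\in P}F(X)_\mu,\qquad F(X)_\mu=\varinjlim_\lambda E_X(\lambda,\lambda+\mu),
\]
the limit being taken along the maps $T_\nu$. By Lemma \ref{le:deep}, $\dim F(X)_\mu=\dim X_\mu$. Let $v_\kappa\in F(V_\kappa)_\kappa$ be the class of $s_{\kappa,\lambda}$.

\subsection{Chevalley generators}
For $\varphi\in E_X(\lambda,\tau)$, with $\lambda$, $\tau$ and $\nu$ regular, put
\[
f_i[\varphi]=\bigl[\Lambda(a^i(\tau,\nu),p_{\lambda,\nu})\varphi\bigr],\qquad
e_i[\varphi]=-\bigl[\Lambda(s_{\tau,\nu},b^i(\lambda,\nu))\varphi\bigr].
\]
By \eqref{eq:rules} and \eqref{eq:ab}, composing either of these maps with $T_{\nu'}$, on either side, replaces $\nu$ by $\nu+\nu'$. So $e_i$ and $f_i$ are well defined, and they do not depend on $\nu$.

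\begin{lemma}\label{le:comm}
On $F(X)_\mu$ we have $[e_i,f_j]=\delta_{ij}h_i(\mu)$.
\end{lemma}

\begin{proof}
Let $\tau=\lambda+\mu$. By \eqref{eq:rules},
\[
e_if_j=-\Lambda(a^j_{12},b^i_{12,3}),\qquad f_je_i=-\Lambda(a^j_{12,3},b^i_{12}),
\]
where the $a$'s belong to the triple $(\tau,\nu,\nu')$ and the $b$'s to $(\lambda,\nu,\nu')$. Decompose $V_\nu\ot V_{\nu'}$. The Cartan component contributes the same amount to both products, by \eqref{eq:ab}. Any other contribution must have depth $\alpha_i$ and also depth $\alpha_j$, so we may assume $i=j$.

Let $x=x(\tau,\nu,\nu')$, $C_\tau=h(\nu)/h(\tau+\nu)$ and $C_\lambda=h(\nu)/h(\lambda+\nu)$. By \eqref{eq:a23}, for the first triple
\[
\Pi_{23}a_{12}=-xC_\tau^{-1}a_{23},\qquad\Pi_{23}a_{12,3}=(1-x)C_\tau^{-1}a_{23},
\]
and for the second $b_{12}a_{23}=-C_\lambda/N(\lambda,\nu)$ and $b_{12,3}a_{23}=C_\lambda/N(\lambda+\nu,\nu')$. By \eqref{eq:rules}, $\Lambda(a_{23},b')$ is $T_{\nu+\nu'-\alpha_i}$ times the scalar $b'a_{23}$ computed in the second triple. With $\xi=\nu+\nu'$, equations \eqref{eq:N} and \eqref{eq:h} now give
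\begin{align*}
[e_i,f_i]&=\frac{C_\lambda}{C_\tau}\Bigl(\frac{x}{N(\lambda+\nu,\nu')}-\frac{1-x}{N(\lambda,\nu)}\Bigr)
=\frac{h(\tau)h(\lambda+\xi)-h(\tau+\xi)h(\lambda)}{K(\lambda)K'(\lambda)h(\xi)}\\
&=\frac{K(\lambda)h(\tau)-K(\tau)h(\lambda)}{K(\lambda)K'(\lambda)}=h(\mu).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{le:param}
After interchanging $K_i$ and $K_i'$ for some $i$, there are $q$ with $\ell(q)=\infty$ and a bicharacter $\epsilon$ on $Q\times P$, alternating on $Q\times Q$, such that
\[
K_i(\mu)=\epsilon(\alpha_i,\mu)\,q^{(\alpha_i,\mu)},\qquad K_i'(\mu)=\epsilon(\alpha_i,\mu)\,q^{-(\alpha_i,\mu)},
\]
and $h_i(\mu)$ is a nonzero constant times $\epsilon(\alpha_i,\mu)[\mu(i)]_{q_i}$.
\end{lemma}

\begin{proof}
The trace of $[e_i,f_i]$ on the $\alpha_i$-string through the highest weight of $F(V_\lambda)$ is zero. Hence $h_i(\varpi_j)=0$ for $j\ne i$, and $h_i(\varpi_i)+h_i(\varpi_i-\alpha_i)=0$. By \eqref{eq:h}, $h_i$ vanishes and $K_i=K_i'$ on the lattice $\mu(i)=0$. In particular $h_i(\varpi_i)\ne0$, and expanding $h_i(2\varpi_i-\alpha_i)=0$ gives $K_i'(\varpi_i-\alpha_i)=K_i(\varpi_i)$. So $K_i'=K_i\circ s_i$; that is,
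\begin{equation}\label{eq:KK}
K_i'(\mu)=K_i(\mu)\,z_i^{-\mu(i)},\qquad z_i=K_i(\alpha_i).
\end{equation}
Thus $h_i$ is proportional to $K_i-K_i'$ if $z_i\ne1$, and to $\mu\mapsto\mu(i)K_i(\mu)$ if $z_i=1$. Since $h_i$ has no zeros on $S$, $z_i$ is $1$ or is not a root of unity. On each coset of $\mathbb Z\alpha_i$, the operator $e_i$ and a multiple of $f_i$ therefore define a weight module for $U_v(\frsl_2)$, where $v^2=z_i$ and $\ell(v)=\infty$.

Next we show that for $i\ne j$,
\begin{equation}\label{eq:sets}
\{K_j(\alpha_i)^{-1},K_j'(\alpha_i)^{-1}\}=\{K_i(\alpha_j),K_i'(\alpha_j)\}
\end{equation}
as multisets. Suppose that $\alpha_j(i)=0$. For regular $\lambda$, the vectors $f_if_jv_\lambda$ and $f_jf_iv_\lambda$ lie in a weight space of dimension one. Applying $e_ie_j$ and $e_je_i$ and taking a determinant gives $h_i(\lambda-\alpha_j)h_j(\lambda-\alpha_i)=h_i(\lambda)h_j(\lambda)$. Hence $K_i(\alpha_j)K_j(\alpha_i)=1$, which is \eqref{eq:sets}.

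Otherwise we may assume that $\alpha_j(i)=-1$. Put $k=K_i(\alpha_j)$ and $k'=K_i'(\alpha_j)=kz_i$. The form of $h_i$ gives
\[
h_i(\mu)+h_i(\mu-\alpha_i)=(k+k')h_i(\mu-\alpha_i-\alpha_j),\qquad kk'h_i(\mu-\alpha_i-2\alpha_j)=h_i(\mu).
\]
By Lemma \ref{le:comm}, these identities say that
\[
y=f_jf_i^2-(k+k')f_if_jf_i+kk'f_i^2f_j
\]
commutes with $e_i$. If $u$ is a lowest weight vector for $U_v(\frsl_2)$ of weight $-n$, then $yu$ has weight $-n-3$ and is killed by $e_i^{n+1}$, so it is zero. Such vectors generate $F(X)$ under $e_i$, and hence $y=0$. Now $[e_j,y]v_\lambda=0$ gives, for deep $\lambda$,
\[
h_j(\lambda-2\alpha_i)-(k+k')h_j(\lambda-\alpha_i)+kk'h_j(\lambda)=0 .
\]
As $\alpha_i(j)\ne0$, the minimal polynomial of translation by $-\alpha_i$ on $h_j$ is quadratic, with roots $K_j(\alpha_i)^{-1}$ and $K_j'(\alpha_i)^{-1}$. This proves \eqref{eq:sets}.

The Dynkin diagram is a tree, so we can make the interchanges one node at a time to arrange $K_j(\alpha_i)K_i'(\alpha_j)=1$ for all $i,j$. Then \eqref{eq:KK} gives $K_i(\alpha_j)K_j(\alpha_i)=z_i^{\alpha_j(i)}=z_j^{\alpha_i(j)}$. It follows that $z_i=q_i^2$ for a single $q$, which we take to be $1$ if $z_i=1$. The formula $\epsilon(\alpha_i,\mu)=K_i(\mu)q^{-(\alpha_i,\mu)}$ defines the required bicharacter.
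\end{proof}

The bicharacter $\epsilon$ amounts to a twist of the associator, as in \cite{NY1}. Choose a bicharacter $B$ on $P$ with $\epsilon(\beta,\beta')=B(\beta,\beta')/B(\beta',\beta)$ on $Q$. Put $\epsilon_0(\beta,\mu)=\epsilon(\beta,\mu)B(\mu,\beta)/B(\beta,\mu)$, which is trivial on $Q\times Q$. Let $\bar\lambda$ denote a fixed representative of $\lambda+Q$, with $\bar0=0$, and set
\[
\chi(\lambda,\mu)=B(\lambda,\mu)\,\epsilon_0(\lambda-\bar\lambda,\mu).
\]
Adding $\beta\in Q$ to $\lambda$ multiplies $\chi$ by $\epsilon(\beta,\mu)B(\mu,\beta)$, and adding it to $\mu$ multiplies $\chi$ by $B(\lambda,\beta)$. So the coboundary of $\chi$ descends to $P/Q$.

On each module in $\cC(\frg,q)$, multiply the action of $f_i$ on weight $\mu$ by $\epsilon(\alpha_i,\mu)B(\mu,\alpha_i)$, and that of $e_i$ by a suitable constant times $B(\mu,\alpha_i)^{-1}$. The new operators satisfy the relations of Lemma \ref{le:comm}. Multiplication by $\chi(\lambda,\mu)$ on $X_\lambda\ot Y_\mu$ carries the rescaled action on $X\ot Y$ to the action given by \eqref{eq:coprod} with the characters of Lemma \ref{le:param}. Hence the rescaled modules, with this tensor product and the associator of vector spaces, form a tensor category
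\begin{equation}\label{eq:R}
\cR\simeq\cC(\frg,q)^\omega
\end{equation}
for some $\omega$. Denote its simple objects by $L(\lambda)$.

The relations of Lemma \ref{le:comm} admit only one irreducible graded module of highest weight $\lambda$. So the submodule of $F(V_\lambda)$ generated by $v_\lambda$ has $L(\lambda)$ as a quotient, and $F(V_\lambda)\cong L(\lambda)$ by dimensions. Thus $F:\cC\to\cR$ is an equivalence of linear categories.

\subsection{The tensor structure}
A weight vector killed by all the $e_i$ is called \emph{singular}. For $Y,Z\in\cR$, the space $\Hom_\FF(Y,Z)=Z\ot Y^*$ is an object of $\cR$, and evaluation on $Y$ is a morphism. By \eqref{eq:coprod}, a homogeneous linear map is singular exactly when it commutes with all the $e_i$.

Coassociativity shows that $\iota_\kappa[\varphi]=[s*\varphi]$ is a well-defined map $F(Y)\to F(V_\kappa\ot Y)$ of weight $\kappa$ that commutes with the $e_i$. It therefore induces a morphism
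\[
J:F(V_\kappa)\ot F(Y)\to F(V_\kappa\ot Y),\qquad J(v_\kappa\ot y)=\iota_\kappa y .
\]
By \eqref{eq:tri}, the target has a filtration with associated graded space $F(V_\kappa)\ot F(Y)$, on which $f_j$ acts as $f_j\ot1$ and $\iota_\kappa y$ becomes $v_\kappa\ot y$. So $J$ is surjective, and hence bijective. Extend it additively to a natural isomorphism $J_{X,Y}$, which is the identity if $X$ or $Y$ is $\one$. The equation
\[
J_{X\ot Y,Z}(J_{X,Y}\ot1)=J_{X,Y\ot Z}(1\ot J_{Y,Z})\,\Phi
\]
defines a natural automorphism $\Phi$ of triple tensor products in $\cR$. It is the identity if one factor is $\one$, and
\begin{equation}\label{eq:pent}
\Phi_{1,2,34}\,\Phi_{12,3,4}=\Phi_{2,3,4}\,\Phi_{1,23,4}\,\Phi_{1,2,3}.
\end{equation}

We must show that $D=\Phi-1$ is zero. If $\zeta\in L(\lambda)\ot L(\nu)$ is singular and generates the submodule $L$, then $\zeta\ot Z$ generates $L\ot Z$. So it is enough to prove that $D(\zeta\ot z)=0$ for all such $\zeta$ and all $z$ in any module $Z$. We use induction on the height of the depth of $\zeta$.

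\medskip\noindent\textbf{1.} \emph{Depth $0$.} Coassociativity gives $J(v_\lambda\ot v_\nu)=F(s)v_{\lambda+\nu}$ and $F(s\ot1)\iota_{\lambda+\nu}=\iota_\lambda\iota_\nu$, which is the assertion.

\medskip\noindent\textbf{2.} \emph{Depth $\alpha_i$, for two regular weights $\kappa,\lambda$.} We omit the index $i$. Represent $z\in F(Z)$ by $\varphi:V_\tau\to Z\ot V_\sigma$ with $\tau$ and $\sigma$ deep, and put $t=K'(\tau)/h(\tau)$. Composing the first equation of \eqref{eq:a23} for $(\kappa,\tau,\nu)$ with $1\ot(1\ot p)(\varphi\ot1)$ gives
\begin{equation}\label{eq:star}
[a(\kappa,\tau)*\varphi]=f\iota_\kappa z-\frac{h(\kappa+\tau)}{h(\tau)}\,\iota_\kappa fz
=J\bigl(fv_\kappa\ot z-t\,h(\kappa)\,v_\kappa\ot fz\bigr).
\end{equation}
Now compose the same equation for $(\kappa,\lambda,\tau)$ with $1\ot1\ot\varphi$. The term $a_{12}$ gives $J(J\ot1)(\zeta\ot z)$, where $\zeta=J^{-1}F(a)v_{\kappa+\lambda-\alpha}$ is nonzero and singular of depth $\alpha$. Put $v=v_\kappa\ot v_\lambda$. By \eqref{eq:star} and Step \textbf{1}, the terms $a_{12,3}$ and $a_{23}$ give the images under $J(1\ot J)$ of
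\[
fv\ot z-t\,h(\kappa+\lambda)\,v\ot fz\qquad\text{and}\qquad v_\kappa\ot fv_\lambda\ot z-t\,h(\lambda)\,v\ot fz .
\]
The terms in $fz$ cancel, so $\Phi(\zeta\ot z)=\zeta'\ot z$ with $\zeta'$ independent of $Z$ and $z$. Taking $Z=\one$ shows that $\zeta'=\zeta$.

\medskip\noindent\textbf{3.} \emph{A consequence of the pentagon.} Suppose that the assertion holds for all depths of smaller height than $\gamma\ne0$. Let $\kappa$ be regular, and let $L(\sigma)\subseteq L(\kappa)\ot L(\lambda)$ be a constituent of depth $0$ or, if $\gamma$ is not simple, of depth $\alpha_j$. Let $\xi\in L(\sigma)\ot L(\nu)$ be singular of weight $\kappa+\lambda+\nu-\gamma$. Decompose $\xi$ according to the depth in the last two factors. Call the component of depth $0$ by the name $\xi_0$. The component of depth $\gamma$ is $v_\kappa\ot\zeta$ with $\zeta$ singular. Applying \eqref{eq:pent} to $\xi\ot z$ and using the hypothesis gives
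\begin{equation}\label{eq:DDD}
D_{12,3,4}(\xi\ot z)=v_\kappa\ot D(\zeta\ot z)+D_{1,23,4}(\xi_0\ot z).
\end{equation}

The vectors $\zeta$ obtained from $\sigma=\kappa+\lambda$ span the singular vectors of depth $\gamma$ in $L(\lambda)\ot L(\nu)$. So do those obtained from the weights $\sigma=\kappa+\lambda-\alpha_j$, taken together. To see this, let $\pi$ extract the coefficient of $v_\kappa$ in the first factor, so that $\pi f_j=K_j(\kappa)f_j\pi$. In any module the singular vectors span a complement to the sum of the images of the $f_j$, and $\zeta\equiv\pi\xi$ modulo that sum. Hence the $\zeta$ represent all the classes of weight $\lambda+\nu-\gamma$ that come from $\pi(L(\sigma))\ot L(\nu)$. Now $L(\lambda)\ot v_\nu$ generates $L(\lambda)\ot L(\nu)$ under the $f_j$, and $\pi(L(\sigma))$ is generated under the $f_j$ by $v_\lambda$ or by $f_jv_\lambda$, respectively. Both claims follow.

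\medskip\noindent\textbf{4.} \emph{Depth $\alpha_i$, for arbitrary weights.} If $\nu$ is regular, take $\sigma=\kappa+\lambda$ in \eqref{eq:DDD}. The first and last terms vanish by Step \textbf{2}. So the assertion holds whenever the second weight is regular.

Now let $\kappa,\lambda$ be arbitrary, let $\zeta\in L(\kappa)\ot L(\lambda)$ be singular of depth $\alpha_i$, and apply \eqref{eq:pent} to $\zeta\ot v_\rho\ot z$. By the cases already proved, this gives
\[
\Phi_{1,2,34}(\zeta\ot v_\rho\ot z)=\Phi(\zeta\ot v_\rho)\ot z .
\]
For $z=v_\rho$, the left side lies in $L(\kappa)\ot L(\lambda)\ot L(2\rho)$, whereas $f_iv_\rho\ot v_\rho\notin L(2\rho)$. So the singular vector $\Phi(\zeta\ot v_\rho)$ has no term in $f_iv_\rho$, and it equals $t\,\zeta\ot v_\rho$ for a scalar $t$. By rigidity, every vector $y$ of every module $Y$ is the image of some $v_\rho\ot z$ under a morphism $L(\rho)\ot Z\to Y$. Naturality gives $\Phi(\zeta\ot y)=t\,\zeta\ot y$, and the case $Y=\one$ gives $t=1$.

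\medskip\noindent\textbf{5.} \emph{Depth $\gamma$ of height at least two.} Take $\sigma=\kappa+\lambda-\alpha_j$ in \eqref{eq:DDD}. The left side vanishes by induction, and the last term lies in $L(\kappa)\ot L(\lambda+\nu)\ot Z$. Hence $D(\zeta\ot z)\in L(\lambda+\nu)\ot Z$ for all singular $\zeta$ of depth $\gamma$. This holds for every pair of weights, including $(\kappa,\lambda+\nu)$. So \eqref{eq:DDD} also shows that $v_\kappa\ot D(\zeta\ot z)\in L(\kappa+\lambda+\nu)\ot Z$.

The intersection of $L(\kappa+\lambda+\nu)$ with $v_\kappa\ot L(\lambda+\nu)$ is the highest weight line. Indeed, it is stable under the $e_j$, and it contains none of the vectors $f_j(v_\kappa\ot v_{\lambda+\nu})$ because $\kappa$ is regular. Thus $D(\zeta\ot z)=v_\lambda\ot v_\nu\ot\vartheta(z)$ for a linear map $\vartheta:Z\to Z$ of weight $-\gamma$. This map commutes with the $e_j$, so it is a singular vector of $Z\ot Z^*$. As $-\gamma$ is not dominant, $\vartheta=0$.

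\medskip
So $\Phi=1$, and $(F,J)$ is a monoidal equivalence. In view of \eqref{eq:R}, we have part (b) of Theorem \ref{th:main}.

\begin{theorem}\label{th:generic}
Every tensor category of type $(\frg,\infty)$ is monoidally equivalent to some $\cC(\frg,q)^\omega$ with $\ell(q)=\infty$, by an equivalence that preserves labels.
\end{theorem}

\section{Roots of unity}\label{se:roots}

\subsection{Tangles of bounded size}
A \emph{word} is a tensor product of the objects $V_{\varpi_j}$, called its \emph{letters}. Its \emph{weight} is the sum of their highest weights, and its \emph{size} $\|u\|$ is the size of that weight. Choose $m_0\ge1$ with $|\mu(i)|\le m_0$ for all weights $\mu$ of the fundamental modules and all $i$, and put $M=(m_0+1)\|\rho\|$. A \emph{move} is a morphism $1\ot g\ot1$ between words, where the source and target of $g$ have size at most $M$. A \emph{tangle} is a composite of moves. The crossings of two letters, and the cups and caps of single letters, are moves.

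The \emph{truncation} of a category consists of the morphism spaces between words of size at most $2M$, with their compositions and with those tensor products that stay in this range. In this subsection, $\ell(q)$ is infinite or so large that $A_{\ell(q)}$ contains all dominant weights of size at most $2M$.

\begin{lemma}\label{le:ladder}
In $\cC(\frg,q)$, every morphism between words is a linear combination of tangles along which the size first weakly decreases and then weakly increases.
\end{lemma}

\begin{proof}
Let $X$ be a letter, and let $\sigma,\tau\in A_{\ell(q)}$ with $E_X(\sigma,\tau)\ne0$. Define $\sigma_0(i)=\min(\sigma(i),m_0)$, $\nu=\sigma-\sigma_0$ and $\tau_0=\tau-\nu$. Then $\tau_0$ is dominant, and
\[
T_\nu:E_X(\sigma_0,\tau_0)\to E_X(\sigma,\tau)
\]
is surjective. It suffices to check this for module maps. A module map $\varphi$ is determined by the coefficient of $v_\sigma$ in $\varphi(v_\tau)$, because $V_\sigma$ is simple. The map $T_\nu$ preserves this coefficient, so it is injective, and the two dimensions agree by \eqref{eq:PRV}.

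For $\tau\in A_{\ell(q)}$, a word $u_\tau$ of weight $\tau$ contains $V_\tau$ once, and its other constituents are lower. Crossings reorder its letters and preserve this summand. We claim that for every word $v$, the space $\Hom(V_\tau,v)$ is spanned by restrictions of weakly increasing tangles $u_\tau\to v$. Write $v=X\ot v'$ and use induction on the length. The space is spanned by the products $\varphi*\varphi'$, with $\varphi=T_\nu\varphi_0$ as above and $\varphi':V_\sigma\to v'$ the restriction of such a tangle $y:u_{\sigma_0}\ot u_\nu\to v'$. Extend $\varphi_0$ by zero to a move $g:u_{\tau_0}\to X\ot u_{\sigma_0}$. The tangle $(1\ot y)(g\ot1)$ restricts to $\varphi*\varphi'$ plus terms with lower middle weight. Induction on $\sigma$ proves the claim.

The dual claim holds for $\Hom(u,V_\tau)$. Composing a tangle $u\to u_\tau$ with a tangle $u_\tau\to v$ gives the corresponding morphism through $V_\tau$, plus morphisms through lower constituents. Induction on $\tau$ finishes the proof.
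\end{proof}

\begin{proposition}\label{pr:eval}
Let $\cA$ be a linear monoidal category whose objects are the words, with $\End(\one)=\FF$, and with truncation isomorphic to that of $\cC(\frg,q)$. Then the subcategory $\cA'$ spanned by tangles is braided and rigid, and the isomorphism extends to a full monoidal functor $\cA'\to\cC(\frg,q)$.
\end{proposition}

\begin{proof}
Let $\cW$ be the linear monoidal category generated by the morphisms in the truncation, subject to all the relations that hold in the truncation. It maps to both $\cA$ and $\cC(\frg,q)$. By Lemma \ref{le:ladder}, the second functor is full and $\cW$ is spanned by tangles. The zigzag identities, and the naturality of the crossing of a letter with a move, are relations of size at most $2M$. So $\cW$ is rigid and braided.

We claim that $\End_\cW(\one)=\FF$. It is enough to prove the following: if $\|u\|,\|v\|<n$, then a tangle $u\to v$ through words of size at most $n$ is a linear combination of tangles through words of size less than $n$.

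Consider a move between words of equal size. Separating off the Cartan component writes it as a multiple of a braid plus a sum of \emph{dips}, where a dip is a move that lowers the size followed by one that restores it. In the same way, an overcrossing is a multiple of the undercrossing plus dips. So we need only treat a tangle $g'\beta g:u\to v$ in which $g$ is a move raising the size to $n$, $\beta$ is a braid, and $g'$ is a move lowering the size. We use induction on the number of crossings in $\beta$. Inserting a dip in place of a crossing gives a product of two such tangles with fewer crossings, so we are free to switch crossings.

Let $I$ be the set of strands of $\beta$ that meet $g$ or $g'$. Their total size $\|I\|$ is at most $2M$. Switch crossings so that every other strand passes over those in $I$. By naturality of the braiding, the tangle becomes
\[
\beta_2\circ\bigl(\beta_1\ot(g'\beta_Ig)\bigr)\circ\beta_0,
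\]
where $\beta_0$ and $\beta_2$ are braids on $u$ and $v$, $\beta_I$ is a braid on $I$, and $\beta_1$ is a braid on the other strands. The morphism $g'\beta_Ig$ can be computed in the truncation, and its source and target have size less than $\|I\|$. By Lemma \ref{le:ladder}, it is a combination of tangles through words of size less than $\|I\|$. This proves the claim.

Now let $g:\one\to u$ in $\cW$ have nonzero image in $\cC(\frg,q)$. By fullness and semisimplicity, some $g':u\to\one$ in $\cW$ makes $g'g$ a nonzero scalar. So $g$ has nonzero image in $\cA$. By rigidity the same holds for all morphisms of $\cW$, and the functor $\cW\to\cC(\frg,q)$ factors through $\cA'$.
\end{proof}

\subsection{Recognition}
The next result is a more precise form of Theorem \ref{th:local}.

\begin{theorem}\label{th:localbis}
For every integer $\ell_1$ there is an $n_0$ such that, if $\cC$ satisfies the hypothesis of Theorem \ref{th:local}, then its truncation is isomorphic to that of some $\cC(\frg,q)^\omega$ with $\ell(q)\ge\ell_1$. The isomorphism extends to a full monoidal functor from the subcategory of $\cC$ spanned by tangles to $\cC(\frg,q)^\omega$.
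\end{theorem}

\begin{proof}
We may assume that $\ell_1$ is large enough for Proposition \ref{pr:eval}. Suppose that the first assertion fails, and let $\cC_n$ be a counterexample for $n_0=n$. Fix a nonprincipal ultrafilter, and let $\FF^*$ be the ultrapower of $\FF$. It is algebraically closed of characteristic $0$. In the ultraproduct of the $\cC_n$, the finite direct sums of the objects $V_\lambda$, $\lambda\in P_+$, form a tensor category of type $(\frg,\infty)$ over $\FF^*$. By Theorem \ref{th:generic}, it is equivalent to $\cC(\frg,q)^\omega$ for some $q=(q_n)\in\FF^*$ with $\ell(q)=\infty$. As $P/Q$ is finite, $\omega$ can be chosen with values in the roots of unity, and hence in $\FF$.

For any fixed bound, $\ell(q_n)$ exceeds it for almost all $n$. The ultraproduct of the truncations of the $\cC(\frg,q_n)$ embeds in the truncation of $\cC(\frg,q)$, since an ultraproduct of module maps is a module map. The dimensions agree, so the two are equal. An isomorphism of truncations is a solution of finitely many polynomial equations. By \L o\'s's theorem, $\cC_n$ and $\cC(\frg,q_n)^\omega$ therefore have isomorphic truncations for almost all $n$, which is a contradiction.

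For the second assertion, note that the subcategory spanned by tangles is graded by $P/Q$. Twist it by $\omega^{-1}$, apply Proposition \ref{pr:eval}, and twist back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Part (b) is Theorem \ref{th:generic}. For part (a), fix a large $\ell_1$, and let $\cC$ be of type $(\frg,\ell)$ with $\ell$ finite and so large that Theorem \ref{th:localbis} applies. After twisting $\cC$, we may assume that $\omega=1$. Put $\ell'=\ell(q)\ge\ell_1$, and let $\cA$ be the additive idempotent completion of the subcategory spanned by tangles. It is rigid and braided, its morphism spaces are finite-dimensional, and there are monoidal functors
\[
\cC\xleftarrow{\ \mathcal I\ }\cA\xrightarrow{\ \mathcal P\ }\cC(\frg,q)
\]
with $\mathcal I$ faithful and $\mathcal P$ full. Indecomposable objects of $\cA$ have local endomorphism rings. So for each $\lambda\in A_{\ell'}$ there is, up to isomorphism, exactly one indecomposable $X_\lambda$ with $\mathcal PX_\lambda\cong V_\lambda$, and $\mathcal P$ kills all the other indecomposables. We show in three steps that $\ell'=\ell$.

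\smallskip\noindent\textbf{1.} \emph{If $\lambda\in A_{\ell'}$, then $\lambda\in A_\ell$ and $\mathcal IX_\lambda\cong V_\lambda$.} This is clear for $0$ and the fundamental weights, and we use induction on $\|\lambda\|$. Write $\lambda=\sigma+\varpi_j$ and $\chi_\sigma\chi_{\varpi_j}=\chi_\lambda+\sum n_\tau\chi_\tau$. The weights $\sigma$ and $\tau$ are smaller and lie in $A_{\ell'}$, so
\[
X_\sigma\ot X_{\varpi_j}\cong X_\lambda\oplus\bigoplus n_\tau X_\tau\oplus Y,\qquad\mathcal PY=0 .
\]
Apply $\mathcal I$. The multiplicities in $V_\sigma\ot V_{\varpi_j}$ are at most the classical ones, and $\mathcal IX_\lambda\ne0$. Hence $V_\lambda$ is an object of $\cC$ and is isomorphic to $\mathcal IX_\lambda$. In particular, $\ell'$ is finite.

\smallskip\noindent\textbf{2.} \emph{No weight of $A_\ell$ lies on the outer wall of $A_{\ell'}$.} Otherwise let $\lambda=\sigma+\varpi_j$ be one of least size. The weights $\sigma$ and $\tau$ above then lie in $A_{\ell'}$, and $\chi_\lambda$ maps to $0$ in the fusion ring of $\cC(\frg,q)$. So $X_\sigma\ot X_{\varpi_j}\cong\bigoplus n_\tau X_\tau\oplus Y$, with $\mathcal PY=0$ and $\mathcal IY\cong V_\lambda$. The braiding of $\cA$ provides an isomorphism $Y^{**}\to Y$. Its trace is zero because $\mathcal PY=0$, and it is nonzero because $\mathcal IY$ is simple.

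\smallskip\noindent\textbf{3.} By the first two steps, neither alcove meets the outer wall of the other. The greatest common divisor of the numbers $(\varpi_j,\theta_\ell)$ is $(\theta_\ell,\theta_\ell)/2$, which divides $\ell$. So the outer wall of $A_\ell$ contains a dominant weight within a bounded distance of each line $\mathbb R\varpi_j$, and likewise for $\ell'$. It follows that the differences
\[
\frac{\ell}{(\varpi_j,\theta_\ell)}-\frac{\ell'}{(\varpi_j,\theta_{\ell'})}
\]
are bounded in terms of $\frg$. Distinct dominant roots are not proportional, so $\theta_\ell=\theta_{\ell'}$ when $\ell$ is large. Since both outer walls contain dominant weights, $\ell=\ell'$.

\smallskip
Thus $\cC$ and $\cC(\frg,q)$ have the same fusion rules. For words $u$ and $v$, the inequalities
\[
\dim\Hom_\cC(u,v)\ge\dim\Hom_\cA(u,v)\ge\dim\Hom_{\cC(\frg,q)}(u,v)
\]
are therefore equalities. Every simple object is a summand of a word, so $\mathcal I$ and $\mathcal P$ are equivalences, and labels are preserved by Step \textbf{1}. This proves (a). Part (c) follows because $\cC(\frg,q)$ is a ribbon category, a twist by a $3$-cocycle preserves pivotality, and $P=Q$ in types $\mathsf G_2$, $\mathsf F_4$ and $\mathsf E_8$.
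\end{proof}

\begin{remark}
In every category covered by Theorem \ref{th:main}, Lemma \ref{le:ladder} shows that the centralizer algebras of words are spanned by tangles. The proof of Proposition \ref{pr:eval} evaluates every closed tangle by relations whose size does not depend on the level.
\end{remark}

\begin{example}
The parameter $q$ can be read from a single $2\times2$ associator matrix. For $\ell=\infty$ and a short simple root, \eqref{eq:N} and Lemma \ref{le:param} give
\[
x(\rho,\rho,\rho)=(q+q^{-1})^{-2}.
\]
Take $\frg$ of type $\mathsf G_2$. A tensor category of type $(\frg,\infty)$ is then equivalent to the completed $3$-tangle category of the $7$-dimensional cross product \cite{BE} exactly when this number is $1/4$.

Our fusion rules involve the whole weight lattice, and this matters. The category of the Kaplansky superalgebra in \cite{BE} has the fusion rules of $\mathsf{SO}(3)$ and a generator of dimension $-1$. The equation $(q^2+1+q^{-2})^2=1$ has no solution with $\ell(q)=\infty$. So this category is not the even part of any tensor category of type $(\frsl_2,\infty)$.
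\end{example}

\end{document}
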